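\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Ex}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{d_{\mathrm{TV}}}

\title{Near-Linear Mixing for Matroid Intersection\\ and Bipartite Holant Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

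\begin{document}

\begin{abstract}
We prove that a local exchange chain on the common independent sets of two arbitrary matroids on $n$ elements mixes in $O(n\log^2n)$ steps. Each step uses $O(\log n)$ independence queries. The result extends to weighted elements, and to log-concave Holant measures on bipartite multigraphs with no dependence on degrees or capacities. We also approximate the number of common bases in time $\tO(n^5+n^4/\eps^2)$, improving the bound $\tO(n^{13}/\eps^2)$ of Chen and Liu.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Few combinatorial structures are known to admit samplers that run in nearly linear time without any sparsity assumption. One family consists of the independent sets of a matroid~\cite{ALOV19,CGM21,ALOVV21}. A second consists of edge sets with degree constraints, which are instances of the Holant framework. For matchings and $b$-matchings on simple graphs, Chen, Chen and Zhang~\cite{CCZ26} proved degree-free spectral independence and a linear relaxation time, and Miao and Yin~\cite{MY26} went on to prove near-linear mixing for matchings. This paper treats a common generalization of the first family and the bipartite case of the second: the intersection of two matroids.

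Let $M_1=(E,\cI_1)$ and $M_2=(E,\cI_2)$ be matroids with $|E|=n$, and let $r\ge1$ be the smaller of their ranks. For positive activities $(\lambda_e)_{e\in E}$, define
\begin{equation}\label{eq:mu}
 \mu(S)=\frac1Z\,\one[S\in\cI_1\cap\cI_2]\prod_{e\in S}\lambda_e,\qquad
 \Lambda=\sum_e\lambda_e,\qquad \lambda_*=\min\{1,\min_e\lambda_e\}.
\end{equation}

\begin{example}[Intersection models]
Two partition matroids give the $\mathbf b$-matchings of a bipartite multigraph. A graphic matroid and a partition matroid give rainbow forests, and branchings of a directed graph. In general, \eqref{eq:mu} describes the Holant measures on bipartite multigraphs in which each vertex requires its selected edges to be independent in some matroid.
\end{example}

Spectral independence is unbounded in this generality. Take a cycle of length $2\ell$, replace each edge by $k$ parallel copies, and let $k\to\infty$. The number of even-numbered edges in a random matching then has mean tending to $\ell/2$ and variance tending to $\ell^2/4$. The covariance criteria of~\cite{CCZ26,MY26} therefore give no uniform bound. We use the following chain, which resembles that of Jerrum and Sinclair~\cite{JS89}.

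\begin{definition}[Exchange chain]\label{def:chain}
Put $\rho=r+\Lambda$. From $S\in\cI_1\cap\cI_2$, make at most one of the following moves.
\begin{enumerate}[label=(\alph*)]
\item Each $a\in S$ is deleted with probability $1/(2\rho)$.
\item Each $a\notin S$ with $S+a\in\cI_2$ is inserted with probability $\lambda_a/(2\rho)$. If this creates a circuit of $M_1$, a uniformly random element of that circuit is deleted.
\end{enumerate}
\end{definition}

Polynomial-time sampling for matroid intersection was obtained only recently, by OpenAI~\cite{Ope26} and by Chen and Liu~\cite{CL26}. The latter give the following running time. It also applies to the common independent sets of a given size, by truncation.

\begin{theorem}[Chen and Liu~\cite{CL26}]
Given independence oracles for two matroids on $n$ elements, the number of common bases can be approximated to relative error $\eps$, with probability $3/4$, in time $\tO(n^{13}/\eps^2)$.
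\end{theorem}

Their main tool is a Poincar\'e inequality, which essentially contains an $O(n)$ relaxation time for the exchange chain at unit activities. A spectral gap alone bounds the mixing time only by $O(nr\log n)$. Our main theorem replaces the factor $r$ by a logarithm.

\begin{theorem}[Near-linear mixing for matroid intersection]\label{thm:main}
For all matroids $M_1,M_2$, all activities and $0<\eps<1/2$, the exchange chain is reversible for $\mu$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item Its mixing time from the worst initial state satisfies
\[
 \tmix(\eps)=O\!\left((r+\Lambda)\Bigl(\log(2r)\log\frac{2n(1+\Lambda)}{\lambda_*}+\log\frac1\eps\Bigr)\right).
\]
\item If $X_0\sim\mu$, then $(X_0,X_t)$ is $\eps$-close to a pair of independent samples for some $t=O((r+\Lambda)\log(n/\eps))$.
\item One step uses $O(\log(2r))$ independence queries.
\end{enumerate}
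At unit activities, the mixing time is thus $O(n\log^2n+n\log(1/\eps))$, and $|\cI_1\cap\cI_2|$ can be approximated to relative error $\eps$ with $\tO(nr/\eps^2)$ queries.
\end{theorem}

\begin{remark}
For two free matroids the chain is a lazy walk on the cube, so (i) is optimal up to one logarithm and (ii) is optimal. If each matroid is graphic or a partition matroid, a step takes $O(\log n)$ amortized time with dynamic trees, as in~\cite{ALOVV21}. Rainbow forests and branchings can then be sampled in near-linear time.
\end{remark}

The same proof covers the signatures studied in~\cite{CG24,CCZ26}. The Holant measure of a multigraph gives an edge set $S$ the weight $\prod_vf_v(\deg_S v)\prod_{e\in S}\lambda_e$. Assume that each $f_v$ is positive on $\{0,\dots,b_v\}$ and zero beyond, and that the ratios $q_v(i)=f_v(i+1)/f_v(i)$ are nonincreasing.

\begin{corollary}[Bipartite Holant measures]\label{cor:holant}
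Consider such a measure on a bipartite multigraph with $m$ edges. Suppose that $0<\gamma\le\lambda_eq_u(i)q_v(j)\le\Theta$ for every edge $e=uv$ and all $i<b_u$, $j<b_v$. Then a reversible chain that inserts, deletes or exchanges one edge per step has
\[
 \tmix(\eps)=O\!\left(m\Theta\Bigl(1+\frac1\gamma\Bigr)\Bigl(\log(2m)\log\frac{2m(1+\Theta)}{\min\{1,\gamma\}}+\log\frac1\eps\Bigr)\right).
\]
For uniform $\mathbf b$-matchings this is $O(m\log^2m+m\log(1/\eps))$, whatever the capacities.
\end{corollary}

Our method also speeds up the algorithms for common bases. An \emph{exchange step} is a weighted basis exchange in one of the two matroids. It costs $O(n)$ independence queries or $O(\log n)$ rank queries, together with $\tO(n)$ arithmetic operations.

\begin{theorem}[Common bases]\label{thm:bases}
Let $M_1,M_2$ be matroids on $n$ elements that have a common basis, and let $0<\eps<1/2$.
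\begin{enumerate}[label=(\roman*)]
\item With $\tO(n^4+Nn^2)$ exchange steps in expectation, one can output $N$ common bases whose joint law is $\eps$-close to that of independent uniform samples.
\item With $\tO(n^4+n^3/\eps^2)$ exchange steps, one can approximate the number of common bases to relative error $\eps$ with probability $3/4$.
\end{enumerate}
\end{theorem}

Existence of a common basis can be tested with $O(n^3)$ queries~\cite{Edm70}. Throughout, $\tO$ hides powers of $\log(nN/\eps)$. Arithmetic operations on reals and draws of uniform or exponential variables have unit cost.

\subsection{Proof overview}\label{sec:overview}

A Bochner inequality bounds $\|\cL\varphi\|_2^2$ below by a curvature term plus a Hessian term. The usual proof of a spectral gap discards the Hessian. We keep it, because it is a sum of Dirichlet forms of smaller instances of the same model. Induction over these instances gives control of the whole spectrum.

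We work with two weight functions $f,g:2^E\to\R_{\ge0}$, where $g$ has downward closed support. Let $\Omega=\{S:f(S)g(S)>0\}$ be nonempty, and let $\mu=fg/Z$ be the normalized product. The \emph{exchange dynamics} of $(f,g)$ runs in continuous time. From $S\in\Omega$, each $a\in S$ is deleted at rate $f(S-a)/f(S)$, and each $a\notin S$ is inserted at rate $g(S+a)/g(S)$. If an insertion produces a set $R$ with $f(R)=0$, then some $b\in R$ is deleted at once, chosen with probability proportional to $f(R-b)$.

Write $-\cL$ for the generator and $\cE(\varphi)=\langle\varphi,\cL\varphi\rangle_\mu$ for its Dirichlet form. We extend a function $\varphi$ on $\Omega$ to the transient sets $R$ by
\begin{equation}\label{eq:extension}
 \varphi(R)=\frac{\sum_{b\in R}f(R-b)\varphi(R-b)}{\sum_{b\in R}f(R-b)},
\end{equation}
and put $\nabla_a\varphi(S)=\varphi(S+a)-\varphi(S)$.

The \emph{link} at $K\subseteq E$ is the pair $(f,\,g(\,\cdot\cup K))$ on the subsets of $E\setminus K$, provided its state space is nonempty. The pair itself is its link at $\varnothing$. For matroids, taking a link deletes $K$ from $M_1$ and contracts it in $M_2$. Write $\mu_a,\cL_a,\cE_a$ for the objects of the link at $a$, and let
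\[
 c_a=\frac1Z\sum_{S\subseteq E-a}f(S)g(S+a)
\]
be the mean insertion rate of $a$. Sums over links omit the elements with $c_a=0$.

For $R\subseteq E$ and $h\in\R^E$, define
\[
 F_0=\sum_{a\in R}f(R-a)h_a^2,\qquad F_1=\sum_{a\in R}f(R-a)h_a,\qquad
 F_2=\sum_{\substack{a,b\in R\\ a\ne b}}f(R-a-b)h_ah_b.
\]
Define $G_0,G_1,G_2$ in the same way, with $a,b\notin R$ and the weights $g(R+a)$ and $g(R+a+b)$.

\begin{definition}[Curved pairs]\label{def:curved}
The pair $(f,g)$ is \emph{$\kappa$-curved} if the dynamics of every link is irreducible, and there are reals $\kappa_f+\kappa_g=\kappa>0$ such that for all $R$ and $h$:
\begin{enumerate}[label=(\alph*)]
\item if $g(R)>0$, then $G_1^2/g(R)-G_2\ge\kappa_gG_0$;
\item if $f(R)>0$, then $F_1^2/f(R)-F_2\ge\kappa_fF_0$;
\item if $f(R)=0$, then some shift $h-t\one$ satisfies $F_1=0$ and $F_2\le-\kappa_fF_0$.
\end{enumerate}
\end{definition}

Conditions (a) and (b) are the spectral curvature conditions of~\cite{CL26}. Condition (c) admits hard constraints in $f$. Every link of a $\kappa$-curved pair is $\kappa$-curved. The following two estimates are proved in Section~\ref{sec:bochner}.

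\begin{lemma}[Bochner inequality with links]\label{lem:bochner}
The dynamics is reversible for $\mu$, and $\cE(\varphi)=\sum_ac_a\|\nabla_a\varphi\|_{2,\mu_a}^2$. If the pair is $\kappa$-curved, then
\begin{equation}\tag{A}\label{eq:A}
 \kappa\,\cE(\varphi)+\sum_ac_a\,\cE_a(\nabla_a\varphi)\le\|\cL\varphi\|_2^2 .
\end{equation}
In particular, every nonzero eigenvalue of $\cL$ is at least $\kappa$.
\end{lemma}

\begin{lemma}[Gradient bound in $L^1$]\label{lem:l1}
If the insertion and deletion rates in every state sum to at most $\rho$, then
\begin{equation}\tag{B}\label{eq:B}
 \sum_ac_a\|\nabla_a\varphi\|_{1,\mu_a}\le2\rho\|\varphi\|_1 .
\end{equation}
\end{lemma}

Together they give our main functional inequality.

\begin{theorem}[Super-Poincar\'e inequality]\label{thm:sp}
Let $(f,g)$ be $\kappa$-curved on $n$ elements. Suppose that in every link the total rate is at most $\rho$ and each nonzero mean insertion rate is at least $c$. Put $\Gamma=n(2+4\rho^2/(c\kappa))$. Then, for all $\varphi$ and all integers $0\le j\le n$,
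\begin{equation}\label{eq:sp}
 \frac{\kappa j}2\|\varphi\|_2^2\le\cE(\varphi)+\kappa\Gamma^j\|\varphi\|_1^2 .
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sp} via fractional powers]
We induct on $j$, for all links at once and with the same $\Gamma$. The case $j=0$ is trivial. Suppose that \eqref{eq:sp} holds for some $j<n$. Apply it to $\nabla_a\varphi$ in the link at $a$, multiply by $c_a$, and sum over $a$. By \eqref{eq:B},
\[
 \sum_ac_a\|\nabla_a\varphi\|_{1,\mu_a}^2\le\frac1c\Bigl(\sum_ac_a\|\nabla_a\varphi\|_{1,\mu_a}\Bigr)^2\le\frac{4\rho^2}c\|\varphi\|_1^2 .
\]
Put $\theta=\kappa j/2+\kappa$. Then \eqref{eq:A} gives
\begin{equation}\label{eq:second-order}
 \langle\varphi,(\theta\cL-\cL^2)\varphi\rangle\le\frac{4\kappa\rho^2}c\,\Gamma^j\|\varphi\|_1^2 .
\end{equation}

This inequality has one power of $\cL$ too many. To remove it, fix a function $\psi$, put $\delta=\kappa/(j+1)$, and take
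\[
 \varphi=(\cL+\delta)^{-1/2}\psi=\frac1{\sqrt\pi}\int_0^\infty t^{-1/2}e^{-\delta t}e^{-t\cL}\psi\,dt .
\]
The semigroup contracts $L^1(\mu)$, so $\|\varphi\|_1^2\le\|\psi\|_1^2/\delta$. Put $\theta'=\kappa(j+1)/2$, so that $\theta-\theta'=\kappa/2$ and $\theta'\delta=\kappa^2/2$. For $x\ge\kappa$ we have
\[
 \frac{\theta x-x^2}{x+\delta}\ge\theta'-x,
\]
since this rearranges to $(\kappa/2+\delta)x\ge\kappa^2/2$. The kernel of $\cL$ consists of the constants, and all other eigenvalues are at least $\kappa$. Expanding \eqref{eq:second-order} in eigenfunctions therefore yields
\[
 \theta'\|\psi\|_2^2-\cE(\psi)-\theta'(\Ex\psi)^2\le\frac{4(j+1)\rho^2}c\,\Gamma^j\|\psi\|_1^2 .
\]
Finally, $(\Ex\psi)^2\le\|\psi\|_1^2$, and $\theta'+4(j+1)\rho^2\Gamma^j/c\le\kappa\Gamma^{j+1}$ because $j+1\le n$.
\end{proof}

Section~\ref{sec:mixing} turns \eqref{eq:sp} into a mixing bound. It also derives from \eqref{eq:A} a trace bound that needs neither $\rho$ nor $c$. Section~\ref{sec:models} checks the hypotheses for our models. Section~\ref{sec:bases} uses the trace bound for common bases, where $c$ may be exponentially small.

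\subsection{Related work}

The integrated Bochner method for particle systems is due to Boudou, Caputo, Dai Pra and Posta~\cite{BCDP06}. G\"obel et al.~\cite{GJMPPS26} used it to reprove a spectral-gap criterion of~\cite{CCCYZ25}. Chen and Liu~\cite{CL26} extended it to products $fg$ with a common support, and introduced the birth and death rates above. The proof of Lemma~\ref{lem:bochner} follows this method, and we claim no novelty for the spectral gap. What we add is the treatment of hard constraints and the induction on the Hessian term.

Super-Poincar\'e inequalities were introduced by Wang~\cite{Wan00}, and their use for mixing follows the Nash method~\cite{DSC96}. The idea of reaching near-linear mixing through such an inequality is taken from Miao and Yin~\cite{MY26}. They derive it from covariance bounds and approximation by low-degree polynomials, neither of which is used here. Our trace bound is a discrete relative of the eigenvalue comparisons for log-concave measures in~\cite{Mil18,BJ21}.

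For common bases, we take from~\cite{CL26} the plan of relaxing the intersection and learning external fields by stochastic gradient descent. Learning weights goes back to~\cite{JSV04}. For the special case of the permanent, a faster algorithm is known~\cite{CGVY26}. Our gain over~\cite{CL26} comes from three sources: a chain whose cost scales with the number of defects, the trace bound, and a descent step of constant size.

The Holant results of~\cite{CCZ26,MY26} concern Glauber dynamics and allow nonbipartite simple graphs. Ours use exchange moves and require bipartiteness. We do not know whether they extend to matroid parity, or whether the second logarithm in Theorem~\ref{thm:main}(i) can be removed.

\subsection{AI disclosure}
The proofs and the text of this paper were produced by an AI system.

\section{Preliminaries}

\subsection{Markov chains}
The mixing time $\tmix(\eps)$ is the first time at which the law of the chain is within total variation distance $\eps$ of stationarity from every start. If a law $\nu$ has density $h$ with respect to $\mu$, then $2\TV(\nu,\mu)\le(\|h\|_2^2-1)^{1/2}$. Summing this over the rows of a $\mu$-reversible kernel $P$ gives
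\begin{equation}\label{eq:trace-tv}
 4\,\Ex_{S\sim\mu}\bigl[\TV(P(S,\cdot),\mu)^2\bigr]\le\tr P^2-1 .
\end{equation}
We call $\nu$ \emph{$W$-warm} if $\nu\le e^W\mu$. This property is preserved by $P$. By the entropy inequality, it implies $\Ex_\nu Y\le W+\log\Ex_\mu e^Y$ for every function $Y$.

We use the standard product estimator; see~\cite{SVV09}.

\begin{lemma}[Annealing]\label{lem:anneal}
Let $\pi_\beta(\omega)=w(\omega)e^{\beta H(\omega)}/Z(\beta)$ with $0\le H\le m$, and let $\beta_j=\beta_0+j\Delta$ with $|\Delta|\le1/m$. Consecutive laws $\pi_{\beta_j}$ are $1$-warm for each other. Given $O(\eps^{-2})$ independent samples from each of them, one can estimate $Z(\beta_J)/Z(\beta_0)$ to relative error $\eps$ with probability $0.99$.
\end{lemma}
\begin{proof}
The first claim is immediate. Write $Z_j=Z(\beta_j)$. For independent $\omega_j\sim\pi_{\beta_j}$, the product $Y=\prod_{j<J}e^{\Delta H(\omega_j)}$ has mean $Z_J/Z_0$, and
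\[
 \frac{\Ex Y^2}{(\Ex Y)^2}=\prod_{j<J}\frac{Z_{j+2}Z_j}{Z_{j+1}^2}=\frac{Z_{J+1}/Z_J}{Z_1/Z_0}\le e .
\]
Average independent copies of $Y$ and apply Chebyshev's inequality.
\end{proof}

\subsection{Lorentzian polynomials}
The following facts are needed only in Section~\ref{sec:bases}.

\begin{theorem}[Br\"and\'en and Huh~\cite{BH20}]\label{thm:bh}
The basis generating polynomial of a matroid is Lorentzian. The Lorentzian property is preserved by nonnegative linear substitutions, by the operators $1+\theta w_i\partial_{w_j}$ with $\theta\ge0$, and by taking the multi-affine part. A nonzero Lorentzian polynomial is log-concave on the positive orthant.
\end{theorem}

\section{The Bochner inequality with hard constraints}\label{sec:bochner}

For a function $\varphi$ on all of $2^E$, put
\[
 Q(\varphi)=\frac1Z\sum_a\sum_{S\subseteq E-a}f(S)g(S+a)\,(\nabla_a\varphi(S))^2 .
\]
The lower end $S$ of a nonzero term lies in $\Omega$, because the support of $g$ is downward closed. Its upper end lies in $\Omega$ or is transient. Hence $Q$ is minimized, among the extensions of a given function on $\Omega$, by the rule \eqref{eq:extension}.

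\begin{proof}[Proof of Lemma~\ref{lem:bochner}]
At each set $R$, we evaluate the forms $F_i,G_i$ on $h_a=\varphi(R\triangle\{a\})-\varphi(R)$, and abbreviate $f=f(R)$ and $g=g(R)$. With the extension \eqref{eq:extension}, the definition of the dynamics reads
\[
 \cL\varphi(R)=-\frac{F_1}f-\frac{G_1}g\qquad(R\in\Omega).
\]
Summation by parts shows that the bilinear form of $Q$ is $-Z^{-1}\sum_R\psi(R)(gF_1+fG_1)$. The terms with $R\notin\Omega$ vanish: if $g=0$ then $G_1=0$, and if $g>0=f$ then $F_1=0$. This form is therefore $\langle\psi,\cL\varphi\rangle_\mu$. We obtain reversibility and $\cE(\varphi)=Q(\varphi)=\sum_ac_a\|\nabla_a\varphi\|_{2,\mu_a}^2$.

To prove \eqref{eq:A}, extend $\varphi$ from $\Omega$ to $2^E$ in order of increasing size. If $g(R)=0$, put $\varphi(R)=0$. If $g(R)>0=f(R)$, apply Definition~\ref{def:curved}(c) to the vector $(\varphi(R-a))_{a\in R}$, and let $\varphi(R)$ be the resulting shift $t$. The condition $F_1=0$ makes this agree with \eqref{eq:extension} on transient sets.

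For distinct $a,b\notin S$, direct expansion gives
\[
 (\nabla_a\nabla_b\varphi(S))^2=\sum_{R\in\{S,\,S+a,\,S+b,\,S+a+b\}}h_a(R)h_b(R).
\]
Multiply by $f(S)g(S+a+b)$, and sum over $S$ and over ordered pairs $(a,b)$. Grouping the right side by $R$, we get
\begin{equation}\label{eq:squares}
 \sum_{a\ne b}\sum_Sf(S)g(S+a+b)(\nabla_b\nabla_a\varphi(S))^2=\sum_R\bigl(gF_2+2F_1G_1+fG_2\bigr).
\end{equation}
For fixed $a$, the function $\nabla_a\varphi$ is an extension of its restriction to the state space of the link at $a$. By the minimizing property of \eqref{eq:extension} in that link, the left side of \eqref{eq:squares} is at least $Z\sum_ac_a\cE_a(\nabla_a\varphi)$.

We bound the right side term by term. For $R\in\Omega$, conditions (a) and (b) give
\begin{align*}
 gF_2+2F_1G_1+fG_2
 &=fg\,(\cL\varphi(R))^2-g\Bigl(\frac{F_1^2}f-F_2\Bigr)-f\Bigl(\frac{G_1^2}g-G_2\Bigr)\\
 &\le fg\,(\cL\varphi(R))^2-\kappa_f\,gF_0-\kappa_g\,fG_0 .
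\end{align*}
If $g>0=f$, the term equals $gF_2\le-\kappa_f\,gF_0$, and $fG_0=0$. If $g=0$, the term vanishes, as do $gF_0$ and $fG_0$. Since $\sum_RgF_0=\sum_RfG_0=Z\,\cE(\varphi)$, summing over $R$ proves \eqref{eq:A}. For an eigenfunction with eigenvalue $x$, it implies $\kappa x\le x^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:l1}]
Let $\mathrm{ins}(S)$ and $\mathrm{del}(S)$ be the total insertion and deletion rates. The left side of \eqref{eq:B} is at most
\[
 \frac1Z\sum_{a,S}f(S)g(S+a)\bigl(|\varphi(S)|+|\varphi(S+a)|\bigr).
\]
The terms $|\varphi(S)|$ sum to $\Ex[\mathrm{ins}\cdot|\varphi|]$. The terms $|\varphi(S+a)|$ with $S+a\in\Omega$ sum to $\Ex[\mathrm{del}\cdot|\varphi|]$. For a transient set $R$, \eqref{eq:extension} gives
\[
 \sum_{a\in R}f(R-a)|\varphi(R)|\le\sum_{a\in R}f(R-a)|\varphi(R-a)| .
\]
The remaining terms therefore sum to at most $\Ex[\mathrm{ins}\cdot|\varphi|]$.
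\end{proof}

\section{From curvature to mixing}\label{sec:mixing}

\subsection{Worst-case initial states}

\begin{proposition}\label{prop:nash}
In the setting of Theorem~\ref{thm:sp}, suppose that $\min_{S\in\Omega}\mu(S)\ge\Gamma^{-J}$ for an integer $1\le J\le n$. Then the chain $P=I-\cL/(2\rho)$ satisfies
\[
 \tmix(\eps)=O\Bigl(J+\frac\rho\kappa\Bigl(\log(2J)\log\Gamma+\log\frac1\eps\Bigr)\Bigr).
\]
\end{proposition}
\begin{proof}
The spectrum of $\cL$ lies in $[0,2\rho]$, so that of $P$ lies in $[0,1]$. Let $h_t$ be the density at time $t$, and put $u_t=\|h_t\|_2^2$. Then $\|h_t\|_1=1$, $u_0\le\Gamma^J$, and
\[
 u_{t+1}\le\langle h_t,Ph_t\rangle=u_t-\cE(h_t)/(2\rho).
\]
If $2\le j\le J$ and $u_t\ge2\Gamma^j$, then \eqref{eq:sp} gives $\cE(h_t)\ge\kappa ju_t/4$. So $u_t$ falls from $2\Gamma^{j+1}$ to $2\Gamma^j$ within $1+8\rho\log\Gamma/(\kappa j)$ steps. Summing over $j$, we reach $u_t\le2\Gamma^2$ within $J+8(\rho/\kappa)\log J\log\Gamma$ steps. From then on, the spectral gap shrinks $u_t-1$ by a factor $e^{-\kappa/\rho}$ per step.
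\end{proof}

\subsection{Warm initial states}

\begin{theorem}[Trace bound]\label{thm:trace}
If $(f,g)$ is $\kappa$-curved on $n$ elements, then $\tr e^{-t\cL}\le\sum_{j=0}^n(ne^{-\kappa t})^j$ for all $t\ge0$.
\end{theorem}
\begin{proof}
Let $x_1\le x_2\le\cdots$ be the nonzero eigenvalues of $\cL$. Let $y_1\le y_2\le\cdots$ be all eigenvalues of $\bigoplus_a\cL_a$, acting on $\bigoplus_aL^2(c_a\mu_a)$. On the span of the eigenfunctions for $x_1,\dots,x_i$, the map $\varphi\mapsto(\nabla_a\varphi)_a$ is injective, and $\|\cL\varphi\|_2^2\le x_i\cE(\varphi)$. By \eqref{eq:A}, the Rayleigh quotient of $\bigoplus_a\cL_a$ is at most $x_i-\kappa$ on the image. The min--max principle gives $y_i\le x_i-\kappa$. Hence
\[
 \tr e^{-t\cL}\le1+e^{-\kappa t}\sum_a\tr e^{-t\cL_a},
\]
and the claim follows by induction on $n$.
\end{proof}

\begin{corollary}[Fresh samples]\label{cor:fresh}
Let $0<\delta<1$ and $t=\kappa^{-1}(W+\log(2n/\delta))$. If the law of $S$ is $W$-warm, then $\Ex\,\TV(e^{-t\cL}(S,\cdot),\mu)\le\delta$.
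\end{corollary}
\begin{proof}
Theorem~\ref{thm:trace} gives $\tr e^{-2t\cL}-1\le2ne^{-2\kappa t}\le e^{-W}\delta^2$. Apply \eqref{eq:trace-tv} and Cauchy--Schwarz.
\end{proof}

The output is thus nearly independent of the entire initial state. A spectral gap alone would give this only after a time proportional to the entropy of $\mu$.

\section{Common independent sets and Holant measures}\label{sec:models}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $f(S)=\one[S\in\cI_1]$ and $g(S)=\one[S\in\cI_2]\prod_{e\in S}\lambda_e$. The exchange chain is then $I-\cL/(2\rho)$. Every link has total rate at most $\rho=r+\Lambda$, and is irreducible through deletions.

\medskip\noindent\emph{Curvature.}
Let $R\in\cI_2$. Two nonloops of $M_2/R$ are independent exactly when they lie in different parallel classes $C$. Hence
\[
 \frac{G_1^2}{g(R)}-G_2=g(R)\sum_C\Bigl(\sum_{a\in C}\lambda_ah_a\Bigr)^2\ge0,
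\]
and we may take $\kappa_g=0$. To see that $\kappa_f=1$, consider the nullity of $R$ in $M_1$.
\begin{itemize}
\item At nullity zero, $F_1^2-F_2=\sum_{a\in R}h_a^2=F_0$.
\item At nullity one, let $C$ be the circuit in $R$, and shift $h$ so that $F_1=\sum_Ch_a=0$. Then $F_2=F_1^2-F_0+2F_1\sum_{R\setminus C}h_a=-F_0$.
\item At nullity two, $F_0=F_1=0$. The set $R-a-b$ is independent exactly when $\{a,b\}$ is a basis of the rank-two matroid $(M_1|R)^*$. Summing over the parallel classes $C$ of that matroid,
\begin{equation}\label{eq:rank-two}
 F_2=\Bigl(\sum_C\sum_{a\in C}h_a\Bigr)^2-\sum_C\Bigl(\sum_{a\in C}h_a\Bigr)^2 .
\end{equation}
A shift of $h$ makes the first square vanish.
\item At larger nullity, all three forms vanish.
\end{itemize}

\medskip\noindent\emph{Insertion rates.}
In the link at $K$, the mean insertion rate of $a$ is nonzero only if $K+a\in\cI_2$. In that case, call a state $S$ \emph{open} if $a\notin S$ and $S\cup K+a\in\cI_2$. Every other state becomes open after one deletion: delete $a$ if it is present, and otherwise delete an element of $S$ on the circuit of $S\cup K+a$. Deleting $b$ divides the weight by $\lambda_b$, so the open states have probability at least $1/(1+\Lambda)$. We may therefore take $c=\lambda_*/(1+\Lambda)$.

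\medskip\noindent\emph{Conclusion.}
Since $Z\le(1+\Lambda)^r$, every state has probability at least $c^r\ge\Gamma^{-r}$. Proposition~\ref{prop:nash} with $J=r$ proves (i). Each eigenvalue $1-x/(2\rho)$ of the chain lies in $[0,e^{-x/(2\rho)}]$, so Theorem~\ref{thm:trace} and \eqref{eq:trace-tv} prove (ii).

For (iii), one query to each matroid tests an insertion. If a circuit is created, order $S+a$ at random and find its shortest dependent prefix by binary search. The last element of that prefix is uniform on the circuit.

To count, apply Lemma~\ref{lem:anneal} with $H=|S|\le r$, raising a common activity from $\eps/(8n)$ to $1$. The initial partition function lies in $[1,e^{\eps/8}]$. This takes $\tO(r/\eps^2)$ samples, each drawn with $\tO(n)$ queries by (i) and (iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:holant}]
Let $U,V$ be the two sides, and discard the edges at vertices with $b_v=0$. By moving factors into the activities, assume that $q_u(0)=1$ for all $u\in U$. Take
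\[
 f(S)=\prod_{u\in U}f_u(\deg_Su),\qquad g(S)=\prod_{e\in S}\lambda_e\prod_{v\in V}f_v(\deg_Sv).
\]
In every link, the nonzero insertion rates lie in $[\gamma,\Theta]$, and the deletion rates $1/q_u(i)$ are at most $\Theta/\gamma$. So we may take $\rho=m\Theta(1+1/\gamma)$.

Fix $R$. Let $H_u$ and $Q_u$ be the sums of $h_a$ and of $h_a^2$ over the edges of $R$ at $u$, and let $k=\deg_Ru$. If $f(R)>0$, then $F_1^2/f(R)^2-F_2/f(R)$ is a sum over $u\in U$. For $k\ge2$ the summand is
\[
 \alpha^2H_u^2-\alpha\alpha'(H_u^2-Q_u)\ge\alpha Q_u,\qquad\text{where }\ \alpha=\frac1{q_u(k-1)}\ge\alpha'=\frac1{q_u(k-2)}\ge1 .
\]
For $k\le1$ it equals $Q_u$. This proves (b) with $\kappa_f=1$. The same computation at the vertices of $V$, with $\lambda_ah_a$ in place of $h_a$, proves (a) with $\kappa_g=0$.

If $f(R)=0$, choose $u$ with $\deg_Ru>b_u$, and shift $h$ so that $H_u=0$. If the total excess over the capacities in $U$ is one, then $F_1=0$ and $F_2=-F_0/q_u(b_u-1)\le-F_0$. If it is two, then $F_0=F_1=0$, and $F_2$ is a positive multiple of $H_uH_{u'}$ or of $H_u^2-Q_u$, so $F_2\le0$. For larger excess all three forms vanish. This proves (c).

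The deletion argument above gives $c=\min\{1,\gamma\}/(1+m\Theta)$, and every state has probability at least $c^m$. Apply Proposition~\ref{prop:nash} with $J=m$.
\end{proof}

\section{Common bases}\label{sec:bases}

For a basis $A$ of $M_1$ and a basis $B$ of $M_2$, let $D=\one_A-\one_B$. Call the elements of $A\triangle B$ \emph{defects}, and write $|D|$ for their number. For a field $x\in\R^E$ and a penalty $0<s\le1$, define
\[
 \pi_{x,s}(A,B)=e^{\langle x,D\rangle-\Phi_s(x)}s^{|D|},\qquad k_s(x)=\Ex_{\pi_{x,s}}|D|,
\]
where $\Phi_s(x)$ normalizes the law. Given $D=0$, the set $A$ is a uniform common basis, whatever $x$ is. We look for a field that makes this event likely.

\subsection{The relaxed measure}\label{sec:relaxed}

Identify $(A,B)$ with the basis $T=A\sqcup(E\setminus B)$ of $M=M_1\oplus M_2^*$. Each $e\in E$ then corresponds to a pair of elements of $M$, and $D_e+1$ counts how many of them lie in $T$. So $\pi_{x,s}\propto fg$, where
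\[
 f(T)=\one[T\text{ is a basis}]\prod_{a\in T}z_a,\qquad g(T)=s^{\#\{\text{empty or full pairs}\}},
\]
and $z_a=e^{x_e}$ on the pair of $e$.

\begin{lemma}\label{lem:soft}
For arbitrary positive $z$, this pair is $s$-curved. Its total rate at $(A,B)$ is at most $ns+|D|/s$, and each jump is one exchange step.
\end{lemma}
\begin{proof}
Every link is irreducible by the basis exchange property. We check that $\kappa_f=0$. If $|R|=n+1$, then $F_2=0$, and a shift gives $F_1=0$. If $R$ is spanning and $|R|=n+2$, then $F_1=0$, and $F_2$ is a positive multiple of \eqref{eq:rank-two} with $h_a/z_a$ in place of $h_a$. In all other cases $F_1=F_2=0$.

The quantity $G_1^2/g(R)^2-G_2/g(R)$ is a sum over pairs. A half-filled pair contributes $s^2h_a^2$. An empty pair contributes $(h_a+h_b)^2/s^2-2h_ah_b\ge h_a^2+h_b^2$. The respective contributions to $G_0/g(R)$ are $sh_a^2$ and $(h_a^2+h_b^2)/s$. Hence $\kappa_g=s$.

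A half-filled pair has insertion rate $s$, and each of the $|D|/2$ empty pairs has rate $2/s$. After inserting $a$, we must delete an element $b$ of the circuit in $T+a$ with probability proportional to $1/z_b$. The circuit can be listed with $O(n)$ independence queries. Alternatively, give each $b\in T+a$ an exponential variable of rate $1/z_b$, sort in decreasing order, and take the last element of the shortest dependent prefix. Binary search finds it with $O(\log n)$ rank queries.
\end{proof}

Fix $\sigma=1/(60n)$ and $s_0=2\sigma/(1+2\sigma^2)$. When $s=s_0$, we write $\pi_x$, $\Phi$ and $k$.

\begin{lemma}[Defect estimates]\label{lem:defects}
For every field $x$, with $D$ drawn from $\pi_x$:
\begin{enumerate}[label=(\roman*)]
\item $\Ex\,\Phi\bigl(x-\frac{\log2}2D\bigr)\le\Phi(x)-k(x)^2/(4n)+4n\sigma^2$;
\item $\log\Ex e^{|D|}\le4k(x)+1$;
\item $k_s(x)/s^2=O(n^2(1+k(x)))$ for all $s_0\le s\le1$.
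\end{enumerate}
\end{lemma}
\begin{proof}
For $u,v\in\R_{>0}^E$, put
\[
 Z(u,v)=\sum_{A,B}\ \prod_{e\in A\setminus B}2u_e\prod_{e\in B\setminus A}2v_e\prod_{e\notin A\triangle B}(1+2u_ev_e).
\]
Identifying the two variables of each pair in the basis polynomial of $M$ gives $p(u)=\sum_{A,B}\prod_eu_e^{D_e+1}$. For fixed $v$, the polynomial $Z(\cdot,v)$ is the multi-affine part of $\prod_e(2v_e+w_e\partial_{u_e})\,p$, evaluated at $w=\one$. By Theorem~\ref{thm:bh}, $Z$ is log-concave in $u$. Exchanging $M_1$ and $M_2$ shows that it is also log-concave in $v$.

Take $u=\sigma e^x$ and $v=\sigma e^{-x}$, so that $Z(u,v)=(1+2\sigma^2)^ne^{\Phi(x)}$. Put $p_e^\pm=\pi_x(D_e=\pm1)$. The derivatives of $\log Z$ in $\log u_e$ and $\log v_e$ are $p_e^++\eta_e$ and $p_e^-+\eta_e$, with the same $\eta_e\in[0,2\sigma^2]$. With coordinatewise products, concavity gives
\begin{equation}\label{eq:tangent}
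 \log\frac{Z(\theta u,v)}{Z(u,v)}\le\sum_e(\theta_e-1)(p_e^++\eta_e)\qquad(\theta\in\R_{>0}^E),
\end{equation}
and likewise in $v$.

Next fix $e$, and write $Z=2v_ey_0+(1+2u_ev_e)y_1+2u_ey_2$ according to the value of $D_e+1$. Repeat the construction above on all other pairs, and set both variables of the pair of $e$ equal to $t$ at the end. This shows that $y_0+y_1t+y_2t^2$ is log-concave for $t>0$. Letting $t\downarrow0$ gives $2y_0y_2\le y_1^2$, and so
\begin{equation}\label{eq:product}
 p_e^+p_e^-=4\sigma^2y_0y_2/Z^2\le2\sigma^2 .
\end{equation}

For (i), Cauchy--Schwarz gives $Z(e^\xi u,e^{-\xi}v)^2\le Z(e^{2\xi}u,v)\,Z(u,e^{-2\xi}v)$ for every $\xi\in\R^E$. Take $\xi=-\frac{\log2}2D$, and apply \eqref{eq:tangent} to both factors. Averaging over $D$ bounds the expected change of $\Phi$ by
\[
 \sum_e\Bigl(-\frac14(p_e^++p_e^-)^2+\frac32p_e^+p_e^-+\frac14\eta_e(p_e^++p_e^-)\Bigr).
\]
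Now use \eqref{eq:product} and $\sum_e(p_e^++p_e^-)^2\ge k(x)^2/n$.

For (ii), note that $|D|=2|A\setminus B|$, so $\Ex e^{|D|}\le Z(e^2u,v)/Z(u,v)$. By \eqref{eq:tangent}, the logarithm of this ratio is at most $(e^2-1)(k(x)/2+2n\sigma^2)\le4k(x)+1$.

For (iii), the case $s\ge1/\sqrt2$ follows from $k_s\le n$. Otherwise write $s=2\tau/(1+2\tau^2)$ with $\sigma\le\tau\le1/\sqrt2$, so that $s\ge\tau$. Since $|A\setminus B|=|B\setminus A|$, we have $Z(\tau^2u/\sigma^2,v)=(1+2\tau^2)^ne^{\Phi_s(x)}$. The logarithm of this expression is concave in $\tau^2$, with derivative
\[
 \frac{k_s}{2\tau^2}+\frac{2(n-k_s)}{1+2\tau^2}.
\]
Comparing with $\tau=\sigma$ gives $k_s/(2\tau^2)\le k(x)/(2\sigma^2)+2n$.
\end{proof}

\subsection{Learning the field}\label{sec:learning}

Fix a small $\delta>0$. A \emph{$W$-refresh} runs the dynamics of Lemma~\ref{lem:soft} from the current state for time $s^{-1}(W+\log(4n/\delta))$. Start with $x_0=0$ and any pair of bases. Put $W_0=n\log(4/s_0)$, so that this start is $W_0$-warm. Round $t=0,\dots,L-1$ consists of three steps.
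\begin{enumerate}
\item Perform a $W_t$-refresh for $\pi_{x_t}$. Call the result $(A_t,B_t)$, with defect vector $D_t$.
\item Perform a $0$-refresh for $\pi_{x_t}$.
\item Put $x_{t+1}=x_t-\frac{\log2}2D_t$ and $W_{t+1}=|D_t|$.
\end{enumerate}

We analyze the \emph{ideal process}, in which the output of each refresh is replaced by an exact sample from its target, independent of the earlier outputs given that target. In this process, given $D_0,\dots,D_t$, the state after step~(2) has law $\pi_{x_t}$. This law is $W_{t+1}$-warm for $\pi_{x_{t+1}}$, because $2\|x_{t+1}-x_t\|_1\le|D_t|$. By Corollary~\ref{cor:fresh}, the real and ideal processes can be coupled to agree except with probability $\delta$ per refresh.

Any refresh, from any state, takes $\tO(n^4)$ steps in expectation. We take $\delta$ to be a sufficiently large constant power of $\eps/(nN)$. The failure of the coupling then has a negligible effect on both the error and the expected cost.

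\begin{lemma}\label{lem:learning}
If $L\ge1600n^2$, then the ideal process satisfies $\frac1L\sum_{t<L}\Ex\,k(x_t)^2\le\frac1{100}$. It takes $\tO(Ln^2)$ exchange steps in expectation.
\end{lemma}
\begin{proof}
We have $\Phi\ge0$ because a common basis exists, and $\Phi(0)\le\log4^n\le2n$. Summing Lemma~\ref{lem:defects}(i) over the rounds gives
\[
 \frac1L\sum_{t<L}\Ex\,k(x_t)^2\le\frac{8n^2}L+16n^2\sigma^2\le\frac1{100}.
\]
A $W$-refresh for $\pi_x$ lasts for time $\tO(n(W+1))$, and its law stays $W$-warm throughout. By Lemma~\ref{lem:defects}(ii), the expected number of defects at each time is at most $W+4k(x)+1$. By Lemma~\ref{lem:soft}, the refresh therefore takes $\tO(n^2(W+k(x)+1)^2)$ steps in expectation. For the first refresh this is $\tO(n^4)$. For the others, Lemma~\ref{lem:defects}(ii) gives $\Ex W_{t+1}^2=O(1+\Ex\,k(x_t)^2)$. Summing over $t$ completes the proof.
\end{proof}

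\subsection{Proof of Theorem~\ref{thm:bases}}

\begin{proof}[Sampling]
Run $L=\max\{1600n^2,2N\}$ rounds, and record $A_t$ whenever $D_t=0$. In the ideal process, the fields depend only on the defect vectors. Given these vectors, the recorded sets are therefore independent uniform common bases. A nonzero $D_t$ has at least two defects, so by Lemma~\ref{lem:learning} the expected fraction of rounds with $D_t\ne0$ is at most $1/20$. With probability at least $9/10$, we record $N$ bases. Repeating the run up to $O(\log(1/\eps))$ times proves (i).
\end{proof}

\begin{proof}[Counting]
Take $L=1600n^2$, and stop after step~(1) of a uniformly random round $t$. Put $x=x_t$. By Lemma~\ref{lem:learning}, $k(x)\le1/2$ with probability at least $24/25$. Assume that this holds. The number of common bases is $\pi_x(D=0)\,e^{\Phi(x)}$. The first factor is at least $3/4$, so $O(\eps^{-2})$ refreshes estimate it to relative error $\eps/10$.

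We estimate $e^{\Phi(x)}$ by two applications of Lemma~\ref{lem:anneal}, each to relative error $\eps/10$. All samples are produced by $1$-refreshes.

First raise $s$ from $s_0$ to $1$, with $H=|D|\le n$. This takes $\tO(n/\eps^2)$ samples. By Lemmas~\ref{lem:soft} and~\ref{lem:defects}(iii), each costs $\tO(n+k_s(x)/s^2)=\tO(n^2)$ steps in expectation.

At $s=1$, the law is a weighted measure on the bases of $M$. The greedy algorithm finds a basis $T^*$ of maximum weight. Take $H=|T\setminus T^*|\le n$, and lower $\beta$ from $0$ to $-\log(4n^2)$. This changes only the weights $z$, so Lemma~\ref{lem:soft} still applies, and each of the $\tO(n/\eps^2)$ samples costs $\tO(n)$ steps. At most $n^{2j}$ bases have $H=j$, so $T^*$ has probability at least $3/4$ at the end. We estimate this probability with $O(\eps^{-2})$ more samples. The final partition function is the known weight of $T^*$ divided by this probability.

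Combining the estimates gives relative error $\eps$. We abort if the number of steps exceeds a large constant times its expected bound $\tO(n^4+n^3/\eps^2)$. With suitable constants, the total failure probability is below $1/4$.
\end{proof}

\begin{thebibliography}{GJMPPS26}
\bibitem[ALOV19]{ALOV19} N. Anari, K. Liu, S. Oveis Gharan, and C. Vinzant. Log-concave polynomials II: High-dimensional walks and an FPRAS for counting bases of a matroid. In \emph{STOC}, 2019.
\bibitem[ALOVV21]{ALOVV21} N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, and T.-D. Vuong. Log-concave polynomials IV: Approximate exchange, tight mixing times, and near-optimal sampling of forests. In \emph{STOC}, 2021.
\bibitem[BCDP06]{BCDP06} A.-S. Boudou, P. Caputo, P. Dai Pra, and G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.}, 232, 2006.
\bibitem[BH20]{BH20} P. Br\"and\'en and J. Huh. Lorentzian polynomials. \emph{Ann. of Math.}, 192, 2020.
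\bibitem[BJ21]{BJ21} M. Bonnefont and A. Joulin. Intertwinings, second-order Brascamp--Lieb inequalities and spectral estimates. \emph{Studia Math.}, 260, 2021.
\bibitem[CCCYZ25]{CCCYZ25} X. Chen, Z. Chen, Z. Chen, Y. Yin, and X. Zhang. Rapid mixing on random regular graphs beyond uniqueness. In \emph{FOCS}, 2025.
\bibitem[CCZ26]{CCZ26} X. Chen, Z. Chen, and X. Zhang. Degree-free spectral independence for log-concave Holant measures. arXiv:2609.18835, 2026.
\bibitem[CG24]{CG24} Z. Chen and Y. Gu. Fast sampling of $b$-matchings and $b$-edge covers. In \emph{SODA}, 2024.
\bibitem[CGM21]{CGM21} M. Cryan, H. Guo, and G. Mousa. Modified log-Sobolev inequalities for strongly log-concave distributions. \emph{Ann. Probab.}, 49, 2021.
\bibitem[CGVY26]{CGVY26} X. Chen, H. Guo, E. Vigoda, and X. Yang. An $\tO(n^3)$-time FPRAS for the permanent. arXiv:2609.20717, 2026.
\bibitem[CL26]{CL26} X. Chen and K. Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724, 2026.
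\bibitem[DSC96]{DSC96} P. Diaconis and L. Saloff-Coste. Nash inequalities for finite Markov chains. \emph{J. Theoret. Probab.}, 9, 1996.
\bibitem[Edm70]{Edm70} J. Edmonds. Submodular functions, matroids, and certain polyhedra. In \emph{Combinatorial Structures and Their Applications}, 1970.
\bibitem[GJMPPS26]{GJMPPS26} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, and L. Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545, 2026.
\bibitem[JS89]{JS89} M. Jerrum and A. Sinclair. Approximating the permanent. \emph{SIAM J. Comput.}, 18, 1989.
\bibitem[JSV04]{JSV04} M. Jerrum, A. Sinclair, and E. Vigoda. A polynomial-time approximation algorithm for the permanent of a matrix with nonnegative entries. \emph{J. ACM}, 51, 2004.
\bibitem[Mil18]{Mil18} E. Milman. Spectral estimates, contractions and hypercontractivity. \emph{J. Spectr. Theory}, 8, 2018.
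\bibitem[MY26]{MY26} T. Miao and Y. Yin. Sampling matchings in near-linear time. arXiv:2609.21936, 2026.
\bibitem[Ope26]{Ope26} OpenAI. Approximate counting of common bases of two matroids. Preprint, \url{github.com/openai/math}, 2026.
\bibitem[SVV09]{SVV09} D. \v{S}tefankovi\v{c}, S. Vempala, and E. Vigoda. Adaptive simulated annealing: A near-optimal connection between sampling and counting. \emph{J. ACM}, 56, 2009.
\bibitem[Wan00]{Wan00} F.-Y. Wang. Functional inequalities for empty essential spectrum. \emph{J. Funct. Anal.}, 170, 2000.
\end{thebibliography}

\end{document}
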